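\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Endpoint bounds for rough convex hypersurfaces]{Endpoint convolution and restriction bounds for convex hypersurfaces without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong-type endpoint convolution and $L^2$ Fourier restriction estimates for the graph of an arbitrary convex function, in every dimension, with an explicit geometric weight. The constants do not depend on the function. As a consequence, if a convex body has quasisymmetric boundary, then the size of its caps decides exactly which $L^p\to L^{p'}$ convolution bounds and which $L^2$ restriction bounds hold for surface measure. These bounds hold even when the corresponding decay estimate for the Fourier transform of the measure is false.
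\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

Let $\varphi:\R^n\to\R$ be convex, put $d=n+1$, and let $w\geq0$ be a Borel function on $\R^n$. Let $\mu_w$ be the measure $w(u)\,du$ lifted to the graph of $\varphi$, and consider
\begin{equation}\label{def:T}
T_wf(x):=f*\mu_w(x)=\int_{\R^n}f\bigl(x-(u,\varphi(u))\bigr)\,w(u)\,du .
\end{equation}
Our purpose is to prove endpoint bounds for $T_w$, and for Fourier restriction to the graph, that are uniform in $\varphi$. We assume no smoothness, and no bound on the number of points in which translates of the graph can meet.

The weight is built from two quantities. If $\varphi$ is differentiable at $v$, set
\[
D_v(h):=\varphi(v+h)-\varphi(v)-\nabla\varphi(v)\cdot h,\qquad
S(v,\delta):=\{v+h: D_v(h)<\delta\}.
\]
The section $S(v,\delta)$ is the projection of a cap of height $\delta$. For $\gamma>0$ we measure the size of the caps at $v$ by
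\[
\rho_\gamma(v):=\inf_{\delta>0}\frac{\delta^\gamma}{|S(v,\delta)|}.
\]
To measure their shape, fix $1<a\leq b$. Let $\Lambda(v)$ be the least $\Lambda\geq1$ for which
\begin{equation}\label{def:Lambda}
0<\Lambda^{-1}t^aD_v(h)\leq D_v(\pm th)\leq\Lambda t^bD_v(h)\qquad(h\neq0,\ t\geq1).
\end{equation}
If there is no such $\Lambda$, or if $\varphi$ is not differentiable at $v$, then $\Lambda(v):=\infty$ and the weights below are understood to vanish at $v$.

\begin{theorem}\label{thm:main}
Let $n\geq1$, $\gamma>0$ and $1<a\leq b$. The following hold for every convex $\varphi:\R^n\to\R$, with constants $C,L$ that depend only on $n,\gamma,a,b$ and the Lebesgue exponents.
\begin{enumerate}
\item[(i)] If $p=\frac{2\gamma+2}{2\gamma+1}$ and $w\leq\Lambda^{-L}\rho_\gamma^{1/(\gamma+1)}$, then
\[
\|T_wf\|_{L^{p'}(\R^d)}\leq C\|f\|_{L^p(\R^d)}.
\]
\item[(ii)] If $2<q,r<\infty$, $\frac1r=\gamma(\frac12-\frac1q)$ and $w\leq\Lambda^{-L}\rho_\gamma^{1-2/q}$, then
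\[
\|\widehat g\|_{L^2(\mu_w)}\leq C\|g\|_{L^{r'}_tL^{q'}_x(\R^n\times\R)}.
\]
\end{enumerate}
\end{theorem}

Part (ii) is dual to a Strichartz estimate for the dispersion relation $\varphi$. When $q=r=2+2/\gamma$ it is an endpoint estimate of Stein--Tomas type, and the weight is the same as in (i).

Either of these two estimates forces the Knapp condition
\begin{equation}\label{Knapp}
\mu_w(\Pi)\leq C|\Pi|^{\gamma/(\gamma+1)}\qquad\text{for all convex bodies }\Pi\subset\R^d.
\end{equation}
In particular, the average of $w$ over $S(v,\delta)$ must be $O\bigl((\delta^\gamma/|S(v,\delta)|)^{1/(\gamma+1)}\bigr)$. So the theorem gives a necessary and sufficient condition whenever $\Lambda$ is bounded and the values of $w$ are controlled by its averages over sections. Surface measure is the main example.

Call a bounded, strictly convex $C^1$ domain $K\subset\R^d$ \emph{quasisymmetric} if there is a constant $\Lambda_0$ such that
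\[
\dist(x,H_y)\leq\Lambda_0\dist(y,H_x)\qquad(x,y\in\partial K),
\]
where $H_x$ is the tangent hyperplane at $x$.

\begin{corollary}\label{cor:bodies}
Let $K\subset\R^d$ be quasisymmetric, let $\sigma$ be surface measure on $\partial K$, and let $\gamma>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\sigma\{y\in\partial K:\dist(y,H_x)<\delta\}\leq C\delta^\gamma$ for all $x\in\partial K$ and $\delta>0$.
\item[(b)] Convolution with $\sigma$ maps $L^{(2\gamma+2)/(2\gamma+1)}(\R^d)$ to $L^{2\gamma+2}(\R^d)$.
\item[(c)] The Fourier transform maps $L^{(2\gamma+2)/(\gamma+2)}(\R^d)$ to $L^2(\sigma)$.
\end{enumerate}
\end{corollary}

Quasisymmetry is the analogue for closed hypersurfaces of the doubling condition on Monge--Amp\`ere measures \cite{GH,FM}. By a theorem of Benoist \cite{Ben03}, it characterizes the domains whose Hilbert geometry is Gromov hyperbolic. It holds for smooth convex domains of finite line type and for uniformly convex $C^{1,1}$ domains. It also holds for strictly convex divisible domains, whose boundaries are not $C^2$ unless they are ellipsoids \cite{Ben04}.

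The value $\gamma=n/2$ corresponds to affine surface measure, whose density is $w_{\rm aff}:=(\det\varphi'')^{1/(d+1)}$. Let $Z_\Lambda$ be the set of $v$ at which $\varphi$ has a second order Taylor expansion with $\varphi''(v)>0$ and
\[
\Lambda^{-1}\langle\varphi''(v)h,h\rangle\leq2D_v(h)\leq\Lambda\langle\varphi''(v)h,h\rangle\qquad(h\in\R^n).
\]
No relation between the Hessians at different points is required.

\begin{corollary}\label{cor:affine}
The estimates
\[
\|T_wf\|_{d+1}\leq A\|f\|_{\frac{d+1}{d}},\qquad
\|\widehat g\|_{L^2(\mu_w)}\leq A\|g\|_{\frac{2(d+1)}{d+3}}
\]
hold in each of the following cases.
\begin{enumerate}
\item[(a)] $\varphi$ is any convex function, $w=w_{\rm aff}\chi_{Z_\Lambda}$, and $A=C_d\Lambda^{C_d}$.
\item[(b)] $\varphi$ is a convex polynomial, $w=w_{\rm aff}$, and $A$ depends only on $d$ and the degree of $\varphi$.
\end{enumerate}
\end{corollary}

One expects these two estimates to hold with $w=w_{\rm aff}$ and $A=C_d$ for every convex $\varphi$. We do not prove this, and we do not remove the factor $\Lambda^{-L}$ from Theorem~\ref{thm:main}.

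The model for results of this kind is the theory of curves. Sj\"olin \cite{Sj} proved a restriction theorem for affine arclength that is uniform over convex plane curves, and Fraccaroli \cite{Fr} removed his smoothness hypothesis. Uniform endpoint bounds for convolution with affine arclength on polynomial curves are due to Oberlin \cite{Ob02} for $d=2$, to Dendrinos, Laghi and Wright \cite{DLW} for $d=3$, and to Stovall \cite{St} for $d\geq4$. The last two works build on Christ's method of refinements \cite{Ch}.

For hypersurfaces there have been two main approaches. The first derives both estimates from the decay $|\widehat\sigma(\xi)|\leq C|\xi|^{-\gamma}$; see \cite{Li,To,Gr}. On smooth convex hypersurfaces of finite line type, Bruna, Nagel and Wainger \cite{BNW} showed that the cap condition (a) implies this decay. Iosevich \cite{Io} showed that on those hypersurfaces (c) implies (a). These two papers are the closest antecedents of Corollary~\ref{cor:bodies}. Decay estimates for less regular convex phases appear in \cite{Green,Greenblatt}, and damped versions in \cite{CDMM}. This approach cannot prove Corollary~\ref{cor:bodies}. In Section~\ref{sec:cor} we exhibit a uniformly convex $C^{1,1}$ graph, in each dimension $n\geq5$, for which the Fourier transform decays no faster than $|\xi|^{-2}$.

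The second approach is due to Oberlin \cite{Ob00,Ob03,Ob12} and was developed by Gressman \cite{Gre}. It uses a change of variables, and it needs a bound on the multiplicity of the resulting map. B\'ezout's theorem supplies such a bound for polynomials, so the convolution half of Corollary~\ref{cor:affine}(b) belongs to that circle of ideas. Convexity supplies no such bound when $d\geq3$. For affine restriction theorems in $\R^3$ we refer also to \cite{CKZ,JLi}.

Our argument uses the fact that both estimates are monotone in the measure. We enlarge $\mu_w$ to a positive measure $\nu$, and we approximate each Littlewood--Paley piece of $\nu$ by a sum of flat wave packets. The approximant has the Fourier decay that $\nu$ lacks. The error is pointwise at most a small multiple of an average of translates of $\nu$, so it can be absorbed. Approximating a rough object at a scale tied to the frequency is familiar from the work of Smith \cite{Sm} and Tataru \cite{Ta} on wave equations with rough coefficients. We sum over scales by the standard Littlewood--Paley argument in (i), and by an atomic decomposition in the manner of Keel and Tao \cite{KT} in (ii).

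\subsection*{Notation}
From Section~\ref{sec:simple} through Section~\ref{sec:main}, $\Lambda\geq1$ is a fixed number. There $A\lesssim B$ means $A\leq C\Lambda^CB$, with $C$ depending only on $n,\gamma,a,b$ and the Lebesgue exponents, and $A\sim B$ means $A\lesssim B\lesssim A$. A parameter $\eps>0$ is called \emph{small} if it is less than a suitable $C^{-1}\Lambda^{-C}$. Primes denote dual exponents, and Fourier transforms have kernel $e^{-ix\cdot\xi}$. For a function or measure $F$ on $\R^n\times\R$, we write $F\star f$ for convolution in the last variable and $\widetilde F(u,\tau)$ for the Fourier transform in the last variable. Finally, $P_\delta(z):=\pi^{-1}\delta/(\delta^2+z^2)$ is the Poisson kernel.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{First reductions and the geometry of sections}\label{sec:simple}

Put $\theta:=1/(\gamma+1)$ in part (i) and $\theta:=1-2/q$ in part (ii), so that $0<\theta<1$. Split $\R^n$ according to the dyadic size of $\Lambda(v)$. Since $L$ is at our disposal, it is enough to prove the two estimates with constants $\lesssim1$ when
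\begin{equation}\label{hyp}
w\leq\rho_\gamma^\theta\qquad\text{and}\qquad\Lambda(v)\leq\Lambda\quad\text{on }Z:=\{w>0\}.
\end{equation}
By monotone convergence we may also assume that $w$ is bounded and that $Z$ is bounded and nonempty. Apart from convexity, we know nothing about $\varphi$ off $Z$.

Convexity of $D_v$ gives
\begin{equation}\label{growth}
|S(v,t\delta)|\leq t^n|S(v,\delta)|\qquad(t\geq1).
\end{equation}
The next lemma is a pointwise form of the engulfing property of sections \cite{GH}.

\begin{lemma}\label{lem:geom}
For $v\in Z$ and $\delta>0$ there is a Euclidean norm $|\cdot|_{v,\delta}$, with open unit ball $E(v,\delta)$, such that the following hold.
\begin{enumerate}
\item[(i)] $v+E(v,\delta)\subset S(v,\delta)\subset v+\sqrt n\Lambda E(v,\delta)$.
\item[(ii)] For all $h$ we have $|h|_{v,\delta}\lesssim1+(D_v(h)/\delta)^{1/a}$. If $|h|_{v,\delta},|h'|_{v,\delta}\lesssim1$, then
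\[
D_v(h)\lesssim\delta,\qquad|D_v(h)-D_v(h')|\lesssim\delta|h-h'|_{v,\delta}.
\]
\item[(iii)] If $v,v'\in Z$ and some $u\in\R^n$ satisfies $|u-v|_{v,\delta}\lesssim1$ and $|u-v'|_{v',\delta}\lesssim1$, then $|\cdot|_{v,\delta}\sim|\cdot|_{v',\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $B=\{h:D_v(h)<\delta,\ D_v(-h)<\delta\}$ is open, bounded, convex and symmetric. If $D_v(h)<\delta$, then $D_v(-h)<\Lambda\delta$ by \eqref{def:Lambda}, and so $h/\Lambda\in B$. John's theorem provides an ellipsoid $E$ with $E\subset B\subset\sqrt nE$. This proves (i).

By (i), $D_v\leq\delta$ on the sphere $|h|_{v,\delta}=1$ and $D_v\geq\delta$ on the sphere $|h|_{v,\delta}=\sqrt n\Lambda$. The first two assertions of (ii) now follow from \eqref{def:Lambda}. The third holds because a convex function that is bounded on a ball is Lipschitz on the concentric ball of half the radius.

For (iii), note that
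\[
\lambda(x):=D_v(x-v)-D_{v'}(x-v')
\]
is affine, and that $|\lambda(u)|\lesssim\delta$ by (ii). On $u+E(v',\delta)$ we have $-\lambda(x)\leq D_{v'}(x-v')\lesssim\delta$. That set is symmetric about $u$, so also $\lambda\lesssim\delta$ on it. Hence $D_v(x-v)\lesssim\delta$ for $x\in u+E(v',\delta)$, and (ii) gives $|x-v|_{v,\delta}\lesssim1$ for these $x$. Since $|u-v|_{v,\delta}\lesssim1$, we conclude that $|\cdot|_{v,\delta}\lesssim|\cdot|_{v',\delta}$. Exchanging $v$ and $v'$ gives the reverse inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deduction of Theorem \ref{thm:main} from two lemmas}\label{sec:reduction}

\subsection{The majorant}
For $s>0$ define
\begin{equation}\label{def:W}
W_s(u):=\sup_{v\in Z}\,w(v)\Bigl(1-\frac{D_v(u-v)}{s}\Bigr)_+ .
\end{equation}
This function is continuous, it increases with $s$, and it satisfies $w\leq W_s\leq\sup w$. It vanishes off $\bigcup_{v\in Z}S(v,s)$.

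Fix $v_0\in Z$. As $Z$ is bounded, for large $\delta$ we have $v_0\in S(v,\delta)$ for every $v\in Z$. By Lemma~\ref{lem:geom}, the union of these sections then has measure $\lesssim|S(v_0,\delta)|\leq\delta^\gamma/\rho_\gamma(v_0)$. Therefore
\begin{equation}\label{apriori}
\|W_\delta\|_{L^{1/\theta}(\R^n)}\leq C_{\varphi,w}(1+\delta)^{\gamma\theta}\qquad(\delta>0).
\end{equation}
We use this only to know that certain norms are finite.

Choose a nonnegative even Schwartz function $\eta$ on $\R$ with $\int\eta=1$ and $\supp\widehat\eta\subset[-1,1]$. Put $\eta_s(z)=s^{-1}\eta(z/s)$. For each $u$ define a positive measure on $\R$ by
\[
\nu_u:=W_{0+}(u)\,\boldsymbol\delta+\int_{(0,\infty)}\eta_s\,d_sW_s(u),
\]
where $\boldsymbol\delta$ is the unit mass at the origin. Its total mass is at most $\sup w$. Define $\nu$ on $\R^d$ by
\[
\int F\,d\nu:=\iint F(u,\varphi(u)+z)\,d\nu_u(z)\,du,
\]
and introduce the positive kernels
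\[
K_\delta(u,z):=W_\delta(u)P_\delta(z-\varphi(u)).
\]
We have $W_{0+}\geq w$, and $\eta_s*P_\delta\gtrsim P_\delta$ for $s\leq\delta$. Hence
\begin{equation}\label{dominate}
\mu_w\leq\nu,\qquad K_\delta\lesssim\nu\star P_\delta\quad(\delta>0).
\end{equation}

Choose an even Schwartz function $\psi$ on $\R$ such that $\widehat\psi\geq0$ is supported in $\{1/2\leq|\tau|\leq2\}$ and $\sum_{j\in\Z}\widehat\psi(2^{-j}\tau)=1$ for $\tau\neq0$. Put $\psi_\delta(z)=\delta^{-1}\psi(z/\delta)$. For every $\delta>0$ and every small $\eps$, we construct in Section~\ref{sec:approx} a Schwartz function $H_{\delta,\eps}$ on $\R^d$ with the following two properties.

\begin{lemma}\label{lem:approx}
We have the pointwise bound
\[
|\nu\star\psi_\delta-H_{\delta,\eps}|\lesssim\eps^{1/2}K_{4\delta}.
\]
\end{lemma}

\begin{lemma}\label{lem:main}
There is $N=N(n,a)$ for which the following hold.
\begin{enumerate}
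\item[(i)] If $\theta=1/(\gamma+1)$, then convolution with $H_{\delta,\eps}$ maps $L^p(\R^d)$ to $L^{p'}(\R^d)$ with norm $\lesssim\eps^{-N}$.
\item[(ii)] If $\theta=1-2/q$, then for each $\tau$ the function $\widetilde H_{\delta,\eps}(\cdot,\tau)$ is a Fourier multiplier from $L^{q'}(\R^n)$ to $L^q(\R^n)$ with norm $\lesssim\eps^{-N}\delta^{\gamma\theta}$. It vanishes unless $1/2\leq\delta|\tau|\leq2$.
\end{enumerate}
\end{lemma}

Granting these, we prove the theorem. Fix $\delta_0>0$. By \eqref{dominate} it suffices to prove each estimate for $\nu\star P_{\delta_0}$ in place of $\mu_w$, with a bound independent of $\delta_0$, and then let $\delta_0\to0$.

\subsection{The convolution estimate}
Write $\|\lambda\|$ for the $L^p\to L^{p'}$ norm of convolution with $\lambda$. This norm does not increase when $\lambda$ is convolved with a probability measure. Also, $|\lambda_1|\leq\lambda_2$ implies $\|\lambda_1\|\leq\|\lambda_2\|$. Set
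\[
\cN:=\sup_{\delta>0}\|K_\delta\star P_{\delta_0}\|.
\]
The kernel here is $W_\delta(u)P_{\delta+\delta_0}(z-\varphi(u))$. Since $2/p'=\theta$ and $1-\theta=\gamma\theta$, Young's inequality bounds its norm by $C\|W_\delta\|_{1/\theta}(\delta+\delta_0)^{-\gamma\theta}$. Thus $\cN<\infty$ by \eqref{apriori}.

Let $\Delta_j$ be a smooth Littlewood--Paley projection in the last variable whose symbol equals $1$ on the support of $\widehat\psi(2^{-j}\cdot)$. For test functions $f,g$,
\[
\langle f*(\nu\star P_{\delta_0}),g\rangle=\sum_{j\in\Z}\bigl\langle\Delta_jf*(\nu\star\psi_{2^{-j}}\star P_{\delta_0}),\Delta_jg\bigr\rangle.
\]
Since $1<p<2$, the Littlewood--Paley and Minkowski inequalities give $\sum_j\|\Delta_jf\|_p^2\lesssim\|f\|_p^2$. Using \eqref{dominate}, then Cauchy--Schwarz, and then the two lemmas, we obtain
\[
\cN\lesssim\|\nu\star P_{\delta_0}\|\lesssim\sup_{\delta>0}\|\nu\star\psi_\delta\star P_{\delta_0}\|\lesssim\eps^{-N}+\eps^{1/2}\cN.
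\]
We choose $\eps\sim1$ small enough to absorb the last term. It follows that $\cN\lesssim1$, and hence that $\|\nu\star P_{\delta_0}\|\lesssim1$. This proves (i).

\subsection{The restriction estimate}
Now $\theta=1-2/q$ and $\gamma\theta=2/r$. We work with the dense class of finite sums of functions $\chi_I(t)g_0(x)$, where $I\subset\R$ has finite measure and $g_0$ is Schwartz. Write $\|g\|$ for the $L^{r'}_tL^{q'}_x$ norm, and put
\begin{equation}\label{def:Q}
\begin{aligned}
Q_\lambda(g,g')&:=\int\widehat g\,\overline{\widehat{g'}}\,d\lambda\\
&\phantom{:}=\iiint\widehat{g(\cdot,t)}(u)\,\overline{\widehat{g'(\cdot,t')}(u)}\,\widetilde\lambda(u,t-t')\,du\,dt\,dt'.
\end{aligned}
\end{equation}
For positive $\lambda$, let $\|\lambda\|$ now denote the supremum of $Q_\lambda(g,g)$ over $\|g\|\leq1$. A translation of $\lambda$ amounts to a modulation of $g$, so again $\|\lambda\star P_\delta\|\leq\|\lambda\|$. If $|\lambda_1|\leq\lambda_2$, then Cauchy--Schwarz gives
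\begin{equation}\label{CS}
|Q_{\lambda_1}(g,g')|\leq\|\lambda_2\|\,\|g\|\,\|g'\|.
\end{equation}

Define $\cN:=\sup_\delta\|K_\delta\star P_{\delta_0}\|$ with this new meaning. The kernel $K_\delta\star P_{\delta_0}$ has partial Fourier transform of modulus $W_\delta(u)e^{-(\delta+\delta_0)|\tau|}$. Apply the H\"older and Hausdorff--Young inequalities in $u$, and Young's inequality in $t$. This gives $\|K_\delta\star P_{\delta_0}\|\leq C\|W_\delta\|_{1/\theta}(\delta+\delta_0)^{-2/r}$. So $\cN<\infty$ by \eqref{apriori}, and $\cN\lesssim\|\nu\star P_{\delta_0}\|$ by \eqref{dominate}.

Let $\|g\|=1$, put $G(t)=\|g(\cdot,t)\|_{q'}$, and let $G^*$ be the decreasing rearrangement of $G$. Partition the support of $G$, up to a null set, into sets $I_k$ $(k\in\Z)$ such that $|I_k|\leq2^k$ and $G\leq G^*(2^k)$ on $I_k$. Put $g_k=g\chi_{I_k}(t)$ and $c_k=2^{k/r'}G^*(2^k)$. Then $\|g_k\|\leq c_k$ and $\sum c_k^{r'}\lesssim1$. Since $r'<2$, we also have $\sum c_k^2\lesssim1$. Dominated convergence in \eqref{def:Q} shows that
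\[
Q_{\nu\star P_{\delta_0}}(g,g)=\sum_{k,l}\sum_jQ_{\nu\star\psi_{2^{-j}}\star P_{\delta_0}}(g_k,g_l).
\]

Fix $j,k,l$ and let $\delta=2^{-j}$. By Lemma~\ref{lem:main}(ii),
\[
|Q_{H_{\delta,\eps}\star P_{\delta_0}}(g_k,g_l)|\lesssim\eps^{-N}2^{-2j/r}\,c_kc_l\,2^{-(k+l)/r'}\min(2^{k+l},2^{j+k},2^{j+l}).
\]
Here the minimum bounds, up to a constant, the measure of the set of $(t,t')\in I_k\times I_l$ with $|t-t'|\leq2^{j+1}$. In terms of $x=k-j$ and $y=l-j$, the exponent of $2$ on the right is
\[
\min(x+y,x,y)-\frac{x+y}{r'}.
\]
Because $2<r<\infty$, the point $(1/r',1/r')$ lies in the interior of the triangle with vertices $(1,1)$, $(1,0)$, $(0,1)$. The exponent is therefore at most $-cm$, where $m:=|k-j|+|l-j|$ and $c=c(r)>0$. Lemma~\ref{lem:approx} and \eqref{CS} control the remainder, and we get
\[
|Q_{\nu\star\psi_\delta\star P_{\delta_0}}(g_k,g_l)|\lesssim c_kc_l\bigl(\eps^{-N}2^{-cm}+\eps^{1/2}\cN\bigr).
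\]

The parameter $\eps$ may be chosen separately for each triple $(j,k,l)$. Take $\eps=\eps_02^{-cm/(2N)}$ with $\eps_0$ small. Both terms then decay geometrically in $m$. Summing first in $j$ and then in $k,l$ gives
\[
\cN\lesssim\|\nu\star P_{\delta_0}\|\lesssim\eps_0^{-N}+\eps_0^{1/2}\cN.
\]
We absorb the last term as before, and (ii) follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proof of Lemma \ref{lem:approx}}\label{sec:approx}

\subsection{A partition of unity}
Fix $\delta$ and $\eps$. Choose a maximal family of points $v_j\in Z$ whose sections $S(v_j,\delta)$ are pairwise disjoint. The family is finite, since $Z$ is bounded and $\varphi$ is locally Lipschitz. Write $E_j=E(v_j,\delta)$, $|\cdot|_j=|\cdot|_{v_j,\delta}$ and $p_j=\nabla\varphi(v_j)$.

Every $S(v,\delta)$ with $v\in Z$ meets some $S(v_j,\delta)$. So by Lemma~\ref{lem:geom} there is $1\leq R\lesssim1$ with
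\[
U:=\bigcup_{v\in Z}S(v,2\delta)\subset\bigcup_j(v_j+RE_j).
\]
If $v_j+2RE_j$ meets $v_{j'}+2RE_{j'}$, then $|\cdot|_j\sim|\cdot|_{j'}$ by Lemma~\ref{lem:geom}(iii). The sets $v_{j'}+E_{j'}$ are disjoint, so a comparison of volumes shows that each $j$ has $\lesssim1$ such neighbors $j'$.

Let $0\leq\beta_j\leq1$ be a standard bump function that equals $1$ on $v_j+RE_j$ and is supported in $v_j+2RE_j$. The functions $\beta_j\prod_{j'<j}(1-\beta_{j'})$ have sum at most $1$, with equality on $U$. Subdivide the $j$th of them by a smooth partition of unity adapted to a grid of mesh $\eps$, in coordinates in which $E_j$ is the unit ball. This produces finitely many functions $\chi_i\geq0$, each attached to an index $j=j(i)$, with these properties:
\begin{itemize}
\item $\sum_i\chi_i\leq1$, with equality on $U$.
\item Each $j$ has $\lesssim\eps^{-n}$ indices $i$ attached to it.
\item $\supp\chi_i\subset v_j+2RE_j$, and $\supp\chi_i$ has $|\cdot|_j$-diameter $\lesssim\eps$.
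\item In coordinates in which $E_j$ is the unit ball, $|\partial^\alpha\chi_i|\lesssim\eps^{-|\alpha|}$ for $|\alpha|\leq N$.
\end{itemize}
Here $N$ is a fixed integer larger than $na'$.

Choose $u_i\in\supp\chi_i$ and put
\[
\ell_i(u):=\varphi(u_i)+p_{j(i)}\cdot(u-u_i).
\]
Then $\varphi(u)-\ell_i(u)=D_{v_j}(u-v_j)-D_{v_j}(u_i-v_j)$. Hence Lemma~\ref{lem:geom}(ii) gives
\begin{equation}\label{phase}
|\varphi-\ell_i|\lesssim\eps\delta\qquad\text{on }\supp\chi_i.
\end{equation}

\subsection{The amplitudes}
Let $0<s\leq2\delta$. For $u\in\supp\chi_i$, only those $v\in Z$ for which $S(v,2\delta)$ meets $\supp\chi_i$ contribute to the supremum in \eqref{def:W}. Fix such a $v$. Lemma~\ref{lem:geom}(iii) gives $|\cdot|_{v,\delta}\sim|\cdot|_{j(i)}$, and this has three consequences.

First, \eqref{hyp} implies that
\[
w(v)\leq\bigl(\delta^\gamma/|S(v,\delta)|\bigr)^\theta\lesssim\bigl(\delta^\gamma/|E_{j(i)}|\bigr)^\theta.
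\]
Second, by Lemma~\ref{lem:geom}(ii), the function $D_v(\cdot-v)$ oscillates by $\lesssim\eps\delta$ on $\supp\chi_i$. Third, since $\eps$ is small, this function is at most $3\delta$ on $\supp\chi_i$. Thus $w(v)\leq4W_{4\delta}(u)$ for every $u\in\supp\chi_i$.

Taking suprema over $v$, we find that for $0<s\leq2\delta$ and $u\in\supp\chi_i$,
\begin{align}
W_s(u_i)&\lesssim\bigl(\delta^\gamma/|E_{j(i)}|\bigr)^\theta,\label{size}\\
W_s(u_i)&\lesssim W_{4\delta}(u),\label{amp1}\\
|W_s(u)-W_s(u_i)|&\lesssim\min(1,\eps\delta/s)\,W_{4\delta}(u).\label{amp2}
\end{align}

\subsection{The approximation}
For $\tau\neq0$, an integration by parts in $s$ gives
\[
\widehat{\nu_u}(\tau)=W_{0+}(u)+\int_{(0,\infty)}\widehat\eta(s\tau)\,d_sW_s(u)=-\int_0^\infty W_s(u)\,\tau\,\widehat\eta\,'(s\tau)\,ds.
\]
On the support of $\widehat\psi(\delta\tau)$, only $s\leq2\delta$ contributes. Define $\kappa_s$ by
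\[
\widehat{\kappa_s}(\tau):=-\delta\tau\,\widehat\eta\,'(s\tau)\,\widehat\psi(\delta\tau).
\]
Then
\begin{equation}\label{piece}
\nu\star\psi_\delta(u,z)=\frac1\delta\int_0^{2\delta}W_s(u)\,\kappa_s(z-\varphi(u))\,ds.
\end{equation}
For $0<s\leq2\delta$, the functions $\widehat{\kappa_s}(\cdot/\delta)$ form a bounded subset of $C_c^\infty(\R)$. Therefore
\begin{equation}\label{kappa}
|\widehat{\kappa_s}|\lesssim1,\qquad|\kappa_s(z)|+\delta|\kappa_s'(z)|\lesssim P_\delta(z).
\end{equation}

We define
\begin{equation}\label{def:H}
H_{\delta,\eps}(u,z):=\frac1\delta\int_0^{2\delta}\sum_iW_s(u_i)\,\chi_i(u)\,\kappa_s(z-\ell_i(u))\,ds.
\end{equation}
For $s\leq2\delta$ the function $W_s$ vanishes off $U$, so we may insert $\sum_i\chi_i(u)$ into \eqref{piece}. By \eqref{phase}, \eqref{amp1}, \eqref{amp2} and \eqref{kappa},
\[
|\nu\star\psi_\delta-H_{\delta,\eps}|(u,z)\lesssim W_{4\delta}(u)P_\delta(z-\varphi(u))\cdot\frac1\delta\int_0^{2\delta}\bigl(\min(1,\eps\delta/s)+\eps\bigr)\,ds.
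\]
The last factor is $\lesssim\eps\log(1/\eps)\lesssim\eps^{1/2}$, and $P_\delta\leq4P_{4\delta}$. This proves Lemma~\ref{lem:approx}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proof of Lemma \ref{lem:main}}\label{sec:main}

\subsection{Counting wave packets}
Let $|\xi|_j^*:=\sup_{h\in E_j}|\xi\cdot h|$. We claim that for all $\xi\in\R^n$ and $t\geq1$,
\begin{equation}\label{count}
\#\{j:|p_j-\xi|_j^*\leq t\delta\}\lesssim t^{na'}.
\end{equation}

Fix an index $j$ in this set, and let $j'$ be any other. With $h=v_{j'}-v_j$, put
\[
\Delta:=D_{v_j}(h)+D_{v_{j'}}(-h)=(p_{j'}-p_j)\cdot h.
\]
Adding and subtracting $\xi$, and using Lemma~\ref{lem:geom}(ii) at both points, we get
\[
\Delta\leq t\delta\,(|h|_j+|h|_{j'})\lesssim t\delta\bigl(1+(\Delta/\delta)^{1/a}\bigr).
\]
Since $a>1$, there is a number $\Delta_0$, independent of $j'$, such that $\delta\leq\Delta_0\lesssim t^{a'}\delta$ and $\Delta<\Delta_0$. In particular $v_{j'}\in S(v_j,\Delta_0)$.

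Now apply Lemma~\ref{lem:geom} at height $\Delta_0$. It shows that $S(v_{j'},\Delta_0)$ is contained in $v_j+R'E(v_j,\Delta_0)$ for some $R'\lesssim1$, and that $|S(v_{j'},\Delta_0)|\sim|E(v_j,\Delta_0)|$. By \eqref{growth}, the disjoint sets $S(v_{j'},\delta)$ each have measure $\gtrsim(\delta/\Delta_0)^n|E(v_j,\Delta_0)|$. Comparing volumes proves \eqref{count}.

\subsection{Fourier decay and interpolation}
Integration by parts gives
\[
|\widehat{\chi_i}(\xi)|\lesssim\eps^n|E_j|\,(1+\eps|\xi|_j^*)^{-N},\qquad j=j(i).
\]
Suppose that $1/2\leq\delta|\tau|\leq2$. Sum first over the indices $i$ attached to each $j$, and then use \eqref{count} and $N>na'$. We obtain
\begin{equation}\label{decay}
\sum_i\frac{|\widehat{\chi_i}(\xi+\tau p_{j(i)})|}{|E_{j(i)}|}\lesssim\eps^{-N}\sum_j\Bigl(1+\frac{|p_j+\xi/\tau|_j^*}{\delta}\Bigr)^{-N}\lesssim\eps^{-N},
\end{equation}
uniformly in $\xi\in\R^n$.

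By \eqref{def:H} it is enough to treat each $s\in(0,2\delta]$ separately. Omit the indices with $W_s(u_i)=0$, and for $0\leq\Re\zeta\leq1$ set
\[
H^\zeta(u,z):=\sum_iW_s(u_i)^{\zeta/\theta}\,\chi_i(u)\,\kappa_s(z-\ell_i(u)).
\]
The kernel to be estimated is $H^\theta$. We have
\[
\widetilde{H^\zeta}(u,\tau)=\widehat{\kappa_s}(\tau)\sum_iW_s(u_i)^{\zeta/\theta}\,\chi_i(u)\,e^{-i\tau\ell_i(u)},
\]
which vanishes unless $1/2\leq\delta|\tau|\leq2$. When $\Re\zeta=0$, the bounds \eqref{kappa} and $\sum\chi_i\leq1$ give
\begin{equation}\label{left}
\|H^\zeta\|_\infty\lesssim\delta^{-1},\qquad\|\widetilde{H^\zeta}\|_\infty\lesssim1.
\end{equation}
When $\Re\zeta=1$, the bounds \eqref{size} and \eqref{decay} give
\begin{equation}\label{right}
\|\widehat{H^\zeta}\|_\infty\lesssim\eps^{-N}\delta^\gamma.
\end{equation}

For (i), regard the first bound in \eqref{left} as an $L^1\to L^\infty$ estimate for convolution on $\R^d$, and \eqref{right} as an $L^2\to L^2$ estimate. Since $1/p'=\theta/2$, Stein's interpolation theorem bounds the $L^p\to L^{p'}$ norm at $\zeta=\theta$ by
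\[
\lesssim\eps^{-N}\delta^{\gamma\theta-(1-\theta)}=\eps^{-N}.
\]

For (ii), fix $\tau$ and consider the multiplier $\widetilde{H^\zeta}(\cdot,\tau)$ on $\R^n$. The second bound in \eqref{left} is an $L^2\to L^2$ estimate for it, and \eqref{right} is an $L^1\to L^\infty$ estimate. Since $1/q=(1-\theta)/2$, interpolation bounds the $L^{q'}\to L^q$ norm at $\zeta=\theta$ by $\lesssim\eps^{-N}\delta^{\gamma\theta}$. This proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:main}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proofs of Corollaries \ref{cor:bodies} and \ref{cor:affine}}\label{sec:cor}

We first convert quasisymmetry into \eqref{def:Lambda}; compare \cite{FM}.

\begin{lemma}\label{lem:qs}
Let $\varphi$ be $C^1$ and strictly convex on an open convex set $\Omega$. Suppose that $D_u(v-u)\leq\Lambda_0D_v(u-v)$ for all $u,v\in\Omega$. Then
\[
t^{1+1/\Lambda_0}D_v(h)\leq D_v(th)\leq t^{1+\Lambda_0}D_v(h)
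\]
whenever $t\geq1$ and $v,v+th\in\Omega$. Moreover, $D_v(-h)\leq2^{1+\Lambda_0}\Lambda_0D_v(h)$ whenever $v\pm h\in\Omega$.
\end{lemma}

\begin{proof}
Let $g(t)=D_v(th)$. Then $tg'(t)-g(t)=D_{v+th}(-th)$, and so
\[
(1+1/\Lambda_0)\,g(t)\leq tg'(t)\leq(1+\Lambda_0)\,g(t).
\]
Integrating this gives the first assertion. Since $g'(1)\geq g(1)\geq0$, we also have
\[
g(-1)\leq g(-1)-g(1)+2g'(1)=D_{v+h}(-2h).
\]
By the first assertion and the hypothesis,
\[
D_{v+h}(-2h)\leq2^{1+\Lambda_0}D_{v+h}(-h)\leq2^{1+\Lambda_0}\Lambda_0\,g(1).\qedhere
\]
\end{proof}

We also recall why \eqref{Knapp} is necessary. By John's theorem we may take $\Pi=x_0+\Pi_0$, with $\Pi_0$ an ellipsoid centered at the origin. For any positive measure $\mu$ we have $\chi_{2\Pi_0}*\mu\geq\mu(\Pi)$ on $\Pi$. So the convolution estimate gives $\mu(\Pi)\leq C|\Pi|^{1/p-1/p'}$. Testing the restriction estimate on a function whose Fourier transform is a bump adapted to $\Pi$ gives $\mu(\Pi)\leq C|\Pi|^{2/q}$, where $q=2+2/\gamma$. Both exponents equal $\gamma/(\gamma+1)$.

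\begin{proof}[Proof of Corollary \ref{cor:bodies}]
In this proof constants may depend on $K$ and $\gamma$.

Suppose that (b) or (c) holds. Let $\Pi=\{y\in\overline K:\dist(y,H_x)\leq\delta\}$. Each section of $\Pi$ parallel to $H_x$ is covered by the orthogonal projection of $\Pi\cap\partial K$, so $|\Pi|\leq\delta\,\sigma(\Pi)$. Together with \eqref{Knapp} for $\sigma$, this gives $\sigma(\Pi)\leq C\delta^\gamma$, and (a) follows.

Now assume (a). By compactness it suffices to treat a neighborhood of one point of $\partial K$. After a rigid motion, $\partial K$ is there the graph of a strictly convex $C^1$ function $\varphi_0$ on a ball $B_{3s}$, with $|\nabla\varphi_0|\leq1$. Distances to tangent hyperplanes are comparable to vertical distances, so $\varphi_0$ satisfies the hypothesis of Lemma~\ref{lem:qs} for some $\Lambda_0\geq1$. Let $m=\max(2,n/\gamma)$ and define
\[
\varphi(u):=\sup_{v\in B_{2s}}\bigl(\varphi_0(v)+\nabla\varphi_0(v)\cdot(u-v)\bigr)+(|u|-2s)_+^m.
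\]
This function is convex on $\R^n$, and it equals $\varphi_0$ on $B_{2s}$.

Let $v\in B_s$. For $|h|\leq s$, the function $D_v(h)$ is governed by Lemma~\ref{lem:qs}. For $|h|\geq s$ we have $c|h|^m\leq D_v(h)\leq C|h|^m$. The lower bound comes from strict convexity and compactness when $s\leq|h|\leq6s$, and from the last term in $\varphi$ when $|h|\geq6s$. Combining the two ranges, we see that $\Lambda(v)$ is bounded on $B_s$ if
\[
a=1+1/\Lambda_0,\qquad b=\max(1+\Lambda_0,m).
\]

For small $\delta$, the section $S(v,\delta)$ lies in $B_{2s}$, and (a) gives $|S(v,\delta)|\leq C\delta^\gamma$. For the remaining $\delta$ we have $|S(v,\delta)|\leq C\delta^{n/m}\leq C\delta^\gamma$. Thus $\rho_\gamma\geq c>0$ on $B_s$. Surface measure is comparable to $du$ there, so Theorem~\ref{thm:main} yields (b), and with $q=r=2+2/\gamma$ it yields (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
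Take $\gamma=n/2$, so that $1/(\gamma+1)=2/(d+1)$. We must bound $\Lambda(v)$ from above and bound $\rho_{n/2}(v)$ from below by a multiple of $(\det\varphi''(v))^{1/2}$.

In case (a), take $a=b=2$. For $v\in Z_\Lambda$ we have $\Lambda(v)\leq\Lambda^2$ and
\[
|S(v,\delta)|\leq C_d(\Lambda\delta)^{n/2}(\det\varphi''(v))^{-1/2},
\]
which is what is needed.

In case (b), constants depend on $d$ and the degree. We may assume that $\varphi$ is strictly convex. Otherwise it is affine on a line, hence on all parallel lines, and then $\det\varphi''\equiv0$. With $g(t)=\varphi(v+th)$,
\[
D_v(h)=\int_0^1(1-t)g''(t)\,dt,\qquad D_{v+h}(-h)=\int_0^1tg''(t)\,dt.
\]
These are comparable, because $g''$ is a nonnegative polynomial of bounded degree. Lemma~\ref{lem:qs} therefore bounds $\Lambda(v)$, for exponents $a,b$ depending only on the degree.

Let $E=E(v,\delta)$. By Lemma~\ref{lem:geom}(ii), $\nabla\varphi$ maps $v+E$ into a translate of $C\delta$ times the polar ellipsoid of $E$. Since $\nabla\varphi$ is injective,
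\[
\int_{v+E}\det\varphi''\leq C\delta^n/|E|.
\]
The value of the nonnegative polynomial $\det\varphi''$ at $v$ is at most $C$ times its average over $v+E$. Hence $\det\varphi''(v)\leq C\delta^n/|S(v,\delta)|^2$ for every $\delta>0$, as required.
\end{proof}

\subsection*{An example}
We finish by showing that the Fourier decay used in the classical proofs can fail. Let $n\geq5$ and $\varphi(u)=\Phi(|u|)$, where $\Phi(s)=s^2+(s-1)_+^2$. The Hessian of $\varphi$ lies between $2I$ and $4I$. So Theorem~\ref{thm:main} applies to every bounded weight, with $a=b=2$ and $\gamma=n/2$. Let $w$ be smooth, radial, compactly supported and equal to $1$ for $|u|\leq2$. Then
\[
\widehat{\mu_w}(0,\tau)=c_n\int_0^\infty e^{-i\tau\Phi(s)}\,w(s)\,s^{n-1}\,ds.
\]
A neighborhood of $s=0$ contributes $O(\tau^{-n/2})$. Elsewhere we integrate by parts. The function $\Phi'$ is continuous, while $\Phi''$ jumps at $s=1$, and so
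\[
\widehat{\mu_w}(0,\tau)=c\,e^{-i\tau}\tau^{-2}+O(\tau^{-5/2})\qquad(\tau\to\infty)
\]
with $c\neq0$. The decay rate is thus at most $2$ for every $n\geq5$, although both endpoint estimates hold with the exponents of the sphere.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
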